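\documentclass[twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htil}{h_{\mathrm{til}}}
\newcommand{\hsp}{h_{\mathrm{sp}}}
\newcommand{\links}{\mathrm{links}}

\title{Poisson Entropy is a Tiling Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the entropy of the Poisson suspension of an arbitrary conservative aperiodic transformation in terms of the transformation itself. It is the Shannon entropy needed to build any finite family of sets by disjoint unions of translates of other sets. We also give a dual formula, and show that the Poisson process has maximal entropy among all invariant point processes with the same intensity. In particular, Poisson entropy vanishes if and only if all quasi-factors have zero entropy. The main step is a dimension-free inverse theorem for the entropy of a Poisson sum of random sets.
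\end{abstract}

\maketitle

\section{Introduction}

\subsection{Poisson entropy}

Throughout, $T$ is an invertible, conservative and aperiodic measure-preserving transformation of a standard $\sigma$-finite space $(X,\mathcal B,\mu)$. The case of interest is $\mu(X)=\infty$.

A \emph{quasi-factor} of $T$ is a random measure on $X$, with mean $\mu$, whose law is invariant under the action of $T$ on measures~\cite{M}. When it is a counting measure, it is called a \emph{$T$-point process}~\cite{JRR}. Each quasi-factor is a probability-preserving system, so it has a Kolmogorov entropy. The basic example is the Poisson process of intensity $\mu$, which gives the \emph{Poisson suspension} $T_*$. Roy~\cite{Roy} proposed to take $h(T_*)$ as the entropy of $T$, and this number is called the \emph{Poisson entropy}.

The older entropies of Krengel~\cite{K67} and Parry~\cite{Parry} are defined directly from $T$. Looking for a natural entropy theory in infinite measure, Janvresse, Meyerovitch, Roy and de la Rue~\cite{JMRR} proved that the three notions agree when some sweep-out set has a return-time partition of finite entropy. In general they obtained bounds: Poisson entropy is at least Parry entropy, and at most the growth rate of the entropy of names. Janvresse and de la Rue~\cite{JR} then built a tower over the dyadic odometer whose Poisson entropy is positive, although the other two entropies vanish. In their example, an observer who only counts particles cannot follow them through long excursions, and this creates entropy.

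Thus neither of the older definitions describes $h(T_*)$, and to our knowledge no general expression of it in terms of $T$ was known. A related problem concerns the theorem of Glasner and Weiss~\cite{GW} that, in finite measure, quasi-factors of a zero-entropy system have zero entropy. Meyerovitch~\cite{M} showed that it fails in infinite measure for Krengel entropy, and proved a relative version. We solve both problems here.

\subsection{Results}

A \emph{local partition} is a finite family $P=(P_a)$ of disjoint sets of measure at most $1$. Their union is the \emph{core} of $P$, and $H(P):=-\sum_a\mu(P_a)\log\mu(P_a)$. We say that a local partition $Q$ \emph{tiles} $P$ if each $P_a$ is, modulo null sets, a finite disjoint union of sets of the form $T^iQ_b$. The \emph{tiling entropy} of $T$ is
$$\htil(T):=\sup_P\ \inf\bigl\{H(Q):\ Q\text{ tiles }P\bigr\}.$$
It is essential that intersections are not allowed. With them one recovers the usual notion of generator, and in infinite measure there are generators of arbitrarily small entropy~\cite{K70}.

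Given weights $\kappa_a\in(0,1]$, we say that $P$ is \emph{$\kappa$-spread} if
$$\mu\bigl(T^{-i_1}P_{a_1}\cap\dots\cap T^{-i_r}P_{a_r}\bigr)\le\kappa_{a_1}\cdots\kappa_{a_r}$$
for all $r\ge1$, all $a_1,\dots,a_r$ and all distinct integers $i_1,\dots,i_r$. We set
$$\hsp(T):=\sup\Bigl\{\sum_a\mu(P_a)\log\frac1{\kappa_a}:\ P\text{ is }\kappa\text{-spread}\Bigr\}.$$
Spread partitions replace the independent partitions of Sinai's factor theorem.

\begin{theo}\label{main}
For every conservative aperiodic transformation $T$,
$$h(T_*)=\htil(T)=\hsp(T).$$
Moreover, every $T$-point process has entropy at most $h(T_*)$.
\end{theo}

\begin{coro}\label{GW}
The following are equivalent: $T$ has zero Poisson entropy; every local partition is tiled by local partitions of arbitrarily small entropy; every quasi-factor of $T$ has zero entropy.
\end{coro}

Section~\ref{Sec:tilings} contains the elementary inequalities. The difficult one is $\hsp(T)\le h(T_*)$, because forgetting the identities of the particles may destroy much information. It is deduced in Section~\ref{Sec:lower} from a finite statement, Theorem~\ref{key}, which says that a Poisson sum of random sets can have small entropy only if these sets can be cut into pieces that occur often.

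The word ``spread'' comes from work on sunflowers and thresholds~\cite{ALWZ,FKNP}. The information-theoretic results closest to Theorem~\ref{key} that we know concern a single set planted in independent noise~\cite{LPRZ}. In our setting the noise consists of the other particles, about which nothing is assumed, and we use a different method.

\section{Tilings and spread partitions}\label{Sec:tilings}

Logarithms are natural. We write
$$\ell(q):=\log(1+1/q),\qquad\varphi(q):=q\,\ell(q)+\log(1+q),\qquad\varphi(0):=0.$$
Then $\varphi(q)$ is the largest entropy of a nonnegative integer variable of mean $q$. The function $\varphi$ is increasing, concave and subadditive. It satisfies $q\log(1/q)\le\varphi(q)\le q\ell(q)+q$, and $\varphi(q)\le q\log(1/q)+2q$ when $q\le1$.

\subsection{The upper bound}

Tiling is a transitive relation. If $Q$ tiles $P$, we always discard the atoms of $Q$ which are null or unused, so that the core of $Q$ has measure at most that of $P$.

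\begin{lemma}\label{small}
For each $\delta\in(0,1)$, every local partition $P$ is tiled by one whose core has measure at most $\delta$.
\end{lemma}

\begin{proof}
Let $A$ be the core of $P$. Rokhlin's lemma for the induced map gives $B\subset A$ with $\mu(B)\le\delta/2$ which meets almost every orbit in $A$. Partition $B$ into countably many sets according to the return time to $B$ and the $P$-name up to this time. Each atom of $P$ is a union of levels of the towers over these sets. Keep finitely many towers, so that the part $A'$ of $A$ which they miss has measure at most $\delta/2$. Their bases and the sets $P_a\cap A'$ form the required partition.
\end{proof}

\begin{prop}\label{upper}
A $T$-invariant point process of intensity $t\mu$, $t\ge1$, has entropy at most $t\,\htil(T)$.
\end{prop}

\begin{proof}
The entropy is the supremum over $P$ of the entropy of the process which counts the particles in the atoms of $P$. By Lemma~\ref{small} and transitivity, $P$ is tiled by some $Q$ with $H(Q)\le\htil(T)+\delta$ whose core has measure at most $\delta$. The counts for $P$ are finite sums of shifted counts for $Q$. So their entropy rate is at most $\sum_b\varphi(t\mu(Q_b))\le t(H(Q)+2\delta)$.
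\end{proof}

\subsection{Construction of spread partitions}

We remove, one after another, the patterns which occur too often. The idea is that of spread approximations in extremal set theory~\cite{KZ}.

\begin{prop}\label{dual}
We have $\htil(T)\le\hsp(T)$.
\end{prop}

\begin{proof}
Fix $P$, $\eta\in(0,1)$, and $\delta$ with $\eta\log(1/\delta)\ge2$. Let $P'$ tile $P$ and have a core of measure at most $\delta$. Choose $Q$ tiling $P'$ whose entropy is within $\delta$ of the infimum. Put $\lambda_b:=\mu(Q_b)\le\delta$ and $\kappa_b:=\lambda_b^{1-\eta}$.

Enumerate all patterns $(i_j,b_j)_{1\le j\le r}$ with $r\ge2$ and $0=i_1<\dots<i_r$. Starting from $Q'_b=Q_b$, we treat them in turn. If $E':=\bigcap_jT^{-i_j}Q'_{b_j}$ has measure at most $\prod_j\kappa_{b_j}$, we do nothing. Otherwise we choose $E\subset E'$, maximal modulo null sets such that the sets $T^{i_j}E$ are disjoint, and we remove $T^{i_j}E$ from $Q'_{b_j}$ for each $j$. By maximality and aperiodicity, $E'\subset\bigcup_{j,j'}T^{i_j-i_{j'}}E$. Hence the pattern no longer occurs, and $\mu(E)\ge\mu(E')/r^2$. Since $2\log r\le r$,
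$$\log\frac1{\mu(E)}\le\Bigl(1-\frac\eta2\Bigr)\sum_j\log\frac1{\lambda_{b_j}}.$$

After finitely many steps, the sets $E$ chosen so far and the sets $Q'_b$ form a local partition which tiles $Q$. Let $S:=\sum_b(\lambda_b-\mu(Q'_b))\log(1/\lambda_b)$. Using $q\log(1/q)\le q\log(1/\lambda)+\lambda$, we see that this partition has entropy at most $H(Q)-\eta S/2+\delta$. By the choice of $Q$, this forces $S\le4\delta/\eta$.

The decreasing limits of the sets $Q'_b$ form a $\kappa$-spread partition, so
$$\hsp(T)\ge(1-\eta)\bigl(H(Q)-4\delta/\eta\bigr).$$
As $Q$ tiles $P$, it remains to let $\delta\to0$ and then $\eta\to0$.
\end{proof}

\section{Entropy of a Poisson superposition}\label{Sec:key}

\subsection{Statement}

Let $V$ be a finite set. A \emph{label} is a symbol with an attached nonempty subset of $V$, its \emph{content}. A \emph{particle} is a nonempty set of labels with disjoint contents, and its \emph{trace} is the union of these contents. A \emph{system} is a finite measure $\nu$ on a finite set of particles.

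Let $\omega$ be a Poisson process of particles with intensity $\nu$. Each occurrence of a label in a particle of $\omega$ is a \emph{point}. The number $Y(a)$ of points with label $a$ is a Poisson variable, with mean denoted by $\lambda(a)$. We set
$$H(\nu):=H\bigl((Y(a))_a\bigr),\qquad N(\nu):=\sum_a\lambda(a).$$

A \emph{tiling} of $\nu$ is a rule, possibly random, which partitions each trace into subsets called tiles. If $q(w)$ is the expected number of particles of $\omega$ having $w\subset V$ as a tile, the cost of the tiling is $\sum_w\varphi(q(w))$. Let $\tau(\nu)$ be the least cost. It depends only on the distribution of the traces.

\begin{theo}\label{key}
For every $\eps\in(0,1]$ there is a constant $C_\eps$ such that, for every $V$ and every system $\nu$,
$$\tau(\nu)\le(1+\eps)H(\nu)+C_\eps N(\nu).$$
\end{theo}

When the labels are the elements of $V$, the counts of tiles determine the $Y(a)$, so $H(\nu)\le\tau(\nu)$. The theorem is a converse, with a constant which depends neither on $V$ nor on the size of the particles.

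Here is the plan. We colour the particles at random and ask how well an observer of the points can guess their colours. Points whose colours look independent contribute their full entropy, and can be used as tiles. When colours can be predicted, we show that some prediction is linear. Its coefficients reveal pairs of points of the same particle, which we merge at a bounded cost per pair.

\subsection{Colourings}

To tell the points apart, we give them independent uniform tags in $[0,1]$. From now on $Y$ denotes the set of points with their labels and tags. It does not show which points belong to the same particle. Given the counts, the tags carry no information. We write $\PP_x$ and $\EE_x$ for the process $\omega$ with one extra particle $x$. By Mecke's formula~\cite[Theorem~4.1]{LP}, an expected sum over the particles of $\omega$ is the $\nu$-integral of the corresponding $\EE_x$.

A \emph{colouring} gives i.i.d.\ values to the particles, each point receiving the value of its particle. The letter $\chi$ denotes a new colouring by uniform signs, and
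$$D(\nu):=H(\chi\mid Y).$$
This number lies between $\|\nu\|\log2$ and $N(\nu)\log2$, where $\|\nu\|$ is the total mass.

We use three operations on systems.
\begin{itemize}
\item \emph{Marking} appends to each label a mark with finitely many values, depending on the particle and on independent randomness attached to it.
\item \emph{Merging} replaces, by a rule depending only on the particle, some groups of its labels by single labels. Each new label records its group, and its content is the union of their contents. One point of the group, chosen by a fixed order on labels, is its \emph{representative} and gives it its tag.
\item \emph{Deleting} removes some labels from all particles, and discards empty particles.
\end{itemize}
Marking and merging preserve $\tau$, and do not increase $N$ or $D$. They increase $H$ by at most the conditional entropy, given $Y$, of the marks or of the groups. Deleting lowers $\tau$ by at most $\sum\varphi(\lambda(a))$, summed over the deleted labels, since their contents can be used as tiles.

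Until the end of the section we fix $\eps$ and a nonzero system $\nu$, and we put
$$N:=N(\nu),\qquad D:=D(\nu),\qquad R:=\Lambda\sqrt{N/D},\qquad n:=\lfloor R^{1/10}\rfloor .$$
Here $\Lambda$ is a large constant depending only on $\eps$. Thus $R\ge\Lambda$ and $N\le R^2D$. The letter $C$ denotes absolute constants. Vectors and matrices are indexed by points, with the Euclidean and Hilbert--Schmidt norms.

A \emph{look at noise $\sigma$} is a vector $Z=G+\sigma\xi$, where $G$ is a new standard Gaussian colouring and the $\xi_v$ are independent standard Gaussian variables. We need the following standard facts. For a $\sigma$-algebra $\F$ containing $Y$ and independent of the values of the noise, with $s=\sigma^{-2}$,
\begin{gather}
I(G;Z\mid\F)\le\frac s2\,\EE\bigl|G-\EE[G\mid\F]\bigr|^2,\label{capacity}\\
\frac d{ds}I(G;Z\mid\F)=\frac12\,\EE\bigl|G-\EE[G\mid\F,Z]\bigr|^2.\label{immse}
\end{gather}
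The second is the identity of Guo, Shamai and Verd\'u~\cite{GSV}. Next, comparison with a Bernoulli measure of parameter $R^{-3}$ shows that a random set $E$ of points satisfies
\begin{equation}\label{subset}
H(E\mid Y)\le3\,\EE|E|\log R+2D/R.
\end{equation}
Finally, if $h$ is a symmetric function of i.i.d.\ variables $B_1,\dots,B_k$, the centred variables $\EE[h\mid B_i]-\EE h$ are orthogonal, and so
\begin{equation}\label{variance}
\operatorname{var}\EE[h\mid B_1]\le(\operatorname{var}h)/k.
\end{equation}

\begin{lemma}\label{colours}
Consider a system $\nu'$ with $N(\nu')\le N$ and $D(\nu')\le D$, and let $Y'$ be its set of points. A colouring with finitely many values, whose law has entropy $h$, has conditional entropy at most $(2+h/\log2)D$ given $Y'$. A look at noise $\sigma\le1$ satisfies
$$I(G;Z\mid Y')\le\bigl(\log(R/\sigma)+C\bigr)D/\log2 .$$
\end{lemma}

\begin{proof}
By the theorem of Knuth and Yao~\cite{KY}, the colour can be generated from fair bits by a binary tree of expected depth at most $2+h/\log2$. We reveal the bits level by level. The particles at a given internal node of depth $l$ form the system $2^{-l}\nu'$, so their next bit costs at most $D(2^{-l}\nu')$. Now $2^lD(2^{-l}\nu')$ is the entropy of a sign colouring given $Y'$ and $l$ others, hence is at most $D$. Summing over the nodes gives the first claim.

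A Gaussian variable can be rounded to finitely many values with mean square error at most $(\sigma/R)^2$ and entropy at most $\log(R/\sigma)+C$. Apply the first claim to the rounded colouring, and~\eqref{capacity} to what remains.
\end{proof}

\subsection{Linear prediction}

The \emph{side information} $\Sigma$ consists of a uniform colouring with $n$ values, called \emph{classes}, and of independent looks $Z^0,\dots,Z^{n^2}$ at noise $\sigma_0$, where $\sigma_0^2=R^{-n}/2$. By Lemma~\ref{colours},
\begin{equation}\label{S}
S:=I(\omega;\Sigma\mid Y)\le Cn^3D\log R.
\end{equation}
In a system obtained by merging, we read $\Sigma$ on the representatives.

The next lemma turns the optimal predictor of $G$ into one whose error is linear in the noise and stays inside each particle. The averaging is inspired by the self-correction of linear functions in~\cite{BLR}.

\begin{lemma}\label{linear}
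Let $\nu'$ be obtained from $\nu$ by merging, with set of points $Y'$. To each particle $x$ of $\nu'$ we can attach a deterministic matrix $L_x$, indexed by $x\times x$, so that the block-diagonal matrix $L$ formed by the $L_x$, $x\in\omega$, has the following properties.
\begin{enumerate}
\item[(a)] $\EE\|L\|^2\le(1+C/n)D/\log2$.
\item[(b)] If $Z=G+t\xi$ is a new look at noise $t\ge1$, some function $\widehat G$ of $(Y',\Sigma,Z)$ satisfies $\EE|\widehat G-G-tL\xi|^2\le Ct^2D/n$.
\item[(c)] The matrix $\widehat L:=\EE[L\mid Y',\Sigma]$ satisfies $\EE\|\widehat L-L\|^2\le C_0D/n$, where $C_0$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
For a look $G+\sigma\xi$, let $f(Y',G+\sigma\xi)$ be the conditional expectation of $G$, and let $\Delta:=(f-G)/\sigma$. By~\eqref{immse}, $\EE|\Delta|^2$ is twice the derivative of $I(G;G+\sigma\xi\mid Y')$ with respect to $\log\sigma^{-2}$. By Lemma~\ref{colours}, we can therefore fix $\sigma$ with $R\le\sigma^{-2}\le R^n$ such that
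$$r:=\EE|\Delta|^2\le(1+C/n)D/\log2 .$$
Put $b(v,u):=\EE[\Delta_v\xi_u\mid\omega]$, and $L_x(v,u):=\EE_x\,b(v,u)$ for $u,v\in x$. Bessel's inequality gives $\EE\|b\|^2\le r$, and (a) follows.

In (b) we may use auxiliary randomness, since it can be removed by taking a conditional expectation. Let $\vartheta:=n^{-1/2}$, and define $\theta\in(0,\pi/2)$ by $\sin\theta=\vartheta\sigma/t$. For each class $c$ and each $i\in\{1,\dots,n^2\}$, we build two inputs for $f$. We complete the points of class $c$ by an independent simulated system of intensity $(1-1/n)\nu'$, carrying its own look at noise $\sigma$. On the points of class $c$ we use the values
$$\cos\theta\,Z^i+(\text{additional Gaussian noise})\pm\sin\theta\,Z .$$
Writing $G^i$ for the colouring in $Z^i$, and choosing the variance of the additional noise suitably, we can put these values in the form
$$\bigl(\cos\theta\,G^i\pm\sin\theta\,G\bigr)+\sigma\bigl(\sqrt{1-\vartheta^2}\,\zeta^i\pm\vartheta\xi\bigr),$$
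where $\zeta^i$ is a standard noise. Each input thus has exactly the law for which $f$ was defined. Let $f_i^\pm$ and $\Delta_i^\pm$ be the outputs and their normalized errors, each point being treated within its own class. Then $\EE|\Delta^\pm_i|^2=r$, and
$$\frac{f_i^+-f_i^-}{2\sin\theta}=G+tU_i,\qquad\text{where }U_i:=\frac{\Delta_i^+-\Delta_i^-}{2\vartheta}.$$
We define $\widehat G$ as the average of these $n^2$ vectors. Given $\omega$, the classes, $G$ and $\xi$, the $U_i$ are i.i.d. Let $\overline U$ be their conditional mean. As $\EE|U_i|^2\le nr$, their average is within mean square distance $r/n$ of $\overline U$.

To compute $\overline U$, fix the completed configuration and expand $\Delta_v$ in Hermite polynomials of the Gaussian colours and noises. Averaging kills the terms involving simulated variables. It multiplies a term of degree $p$ in the colours and $p'$ in the noises by $(\pm\sin\theta)^p(\pm\vartheta)^{p'}$. So in $\overline U$ the terms of even degree cancel, those with $(p,p')=(0,1)$ are unchanged, and all others are multiplied by at most $\max(\sigma,\vartheta^2)\le n^{-1/2}$. Hence, up to a total mean square error $r/n$,
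$$\overline U_v=\sum_{u\text{ in the class of }v}b'(v,u)\,\xi_u ,$$
where $b'(v,u)$ is the conditional expectation of $b(v,u)$ given the particles of this class.

Two distinct particles have the same class with probability $1/n$. So the pairs $(v,u)$ from distinct particles contribute to $\EE\|b'-L\|^2$ at most $1/n$ times their contribution to $\EE\|b\|^2$. The same holds for pairs in one particle $x$, by~\eqref{variance} applied under $\PP_x$ to the $n$ classes of other particles. Thus $\EE\|b'-L\|^2\le r/n$, which proves (b).

This estimator does not use $Z^0$. Apply it with $t=1$ to $Z:=Z^0+(1-\sigma_0^2)^{1/2}\zeta$, where $\zeta$ is an auxiliary standard noise. Average $(1-\sigma_0^2)^{-1/2}\widehat G_v\zeta_u$ over the auxiliary randomness. This gives a matrix determined by $(Y',\Sigma)$. By (b) and Bessel's inequality, it is within mean square distance $CD/n$ of $L$, and (c) follows.
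\end{proof}

\subsection{The cost of links}

Merging must depend on the particle alone, so that the merged system is still Poisson. The observer will then miss some of the merged pairs, and a priori such a miss could be very expensive. We show that this is not so on average.

Suppose that each particle $x$ of $\nu$ has a deterministic set of \emph{links} $(k,u,v)$, where $u,v\in x$ and $k$ is a \emph{round} number in a finite range.

\begin{lemma}\label{link}
Suppose that for each $k$ there is a list of pairs of points, determined by $Y$, $\Sigma$ and the links of earlier rounds, which does not depend on the tags. Assume that each link of each particle $x$ is in the list of its round with $\PP_x$-probability at least $7/8$. Let $m$ be the expected number of links plus the expected total length of the lists. Then
$$H(\links\mid Y)\le C(m+S+D).$$
\end{lemma}

\begin{proof}
Order all triples $e=(k,u,v)$ lexicographically, by round and by tags. Let $p(e)$ be the conditional probability that $e$ is a link, given $Y$, $\Sigma$ and the status of the earlier triples. Put
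$$A:=\EE\sum_{\text{links }e}\log\frac1{p(e)}<\infty .$$
The chain rule and the inequality $(1-p)\log\frac1{1-p}\le p$ give
\begin{equation}\label{chain}
A\le H(\links\mid Y,\Sigma)\le A+m .
\end{equation}

Consider a second observer, who sees a uniform colouring of the particles into $64$ \emph{groups}, and $64$ independent versions $\Sigma^1,\dots,\Sigma^{64}$ of $\Sigma$. His additional information about $\omega$ is at most $6D+63S$. Let $p^i$ be the version of $p$ which uses $\Sigma^i$. If the two points of $e$ are in the same group, let $p'(e)$ be the average over $i$ of the conditional expectation of $p^i(e)$, given all the data of the particles of this group. Otherwise let $p'(e)=0$.

The groups are independent, so the second observer knows $p'(e)$ when the turn of $e$ comes. Also $\EE\sum_ep'(e)\le\EE\sum_ep(e)$, which is the expected number of links. Applying~\eqref{chain} to both observers, and Gibbs' inequality to the second, we get
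\begin{equation}\label{second}
A\le\EE\sum_{\text{links }e}\log\frac1{p'(e)}+m+6D+63S .
\end{equation}

Fix a particle $x$, its tags, and one of its links $e$. Let $\pi(y):=\PP_x(p(e)<\mathrm e^{-y})$, and let $y_0$ be the least $y\ge0$ with $\pi(y)\le1/4$. Let $\psi(y)$ be the average over $i$ of the conditional probability of $\{p^i(e)<\mathrm e^{-y}\}$ given the data of the group of $x$. It has mean $\pi(y)$.

Given the particles of this group and their tags, the $64$ terms of $\psi(y)$ are i.i.d.\ in $[0,1]$. By~\eqref{variance}, their conditional mean has variance at most $\pi(y)/64$. Hence $\operatorname{var}\psi(y)\le\pi(y)/32$, and Chebyshev's inequality gives $\PP_x(\psi(y)>1/2)\le\pi(y)/2$ for $y\ge y_0$. Since $p'(e)\ge\mathrm e^{-y}(1-\psi(y))$, integration over $y$ yields
\begin{equation}\label{contraction}
\EE_x\log\frac1{p'(e)}\le\log2+y_0+\frac12\,\EE_x\log\frac1{p(e)} .
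\end{equation}

If $y<y_0$, then with $\PP_x$-probability at least $1/8$ the link $e$ is listed and $p(e)<\mathrm e^{-y}$. But by the definition of $p$, the expected number of listed links with $p(e)<\mathrm e^{-y}$ is at most $m\mathrm e^{-y}$. So the expected sum of $y_0$ over all links is at most $8m$. Now~\eqref{second} and~\eqref{contraction} give $A\le A/2+C(m+S+D)$. We conclude with~\eqref{chain} and $H(\links\mid Y)\le S+H(\links\mid Y,\Sigma)$.
\end{proof}

\subsection{Free and bound points}

Put $\gamma:=n^{-1/5}$.

\begin{lemma}\label{separate}
By merging and marking we can obtain from $\nu$ a system $\nu_1$, with set of points $Y_1$ and $N_1:=N(\nu_1)$, whose labels are divided into \emph{free} and \emph{bound} ones so that
\begin{enumerate}
\item[(a)] $H(\nu_1)\le H(\nu)+C(N-N_1)+n^4D$;
\item[(b)] the expected number $N_F$ of free points satisfies $N_F\log2\le(1+\gamma)D$;
\item[(c)] the restriction $\chi_B$ of $\chi$ to the bound points satisfies $H(\chi_B\mid Y_1)\le\gamma D$.
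\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Merging.} We proceed in rounds, starting from $\nu$. Let $\nu'$ be the current system, and let $L$ and $\widehat L$ be given by Lemma~\ref{linear}. Let $L_v^\circ$ be row $v$ of $L$ with its diagonal entry replaced by $0$. Let $\alpha$ be the matrix with rows $L_v^\circ/(1+|L_v^\circ|^2)^{1/2}$, and define $\widehat\alpha$ from $\widehat L$ in the same way. This normalization is $1$-Lipschitz, so $\EE\|\widehat\alpha-\alpha\|^2\le C_0D/n$. We stop if
$$W:=\EE\|\alpha\|^2<64\,C_0D/n .$$

Otherwise, call a pair $(v,u)$ of a particle $x$ \emph{reliable} if
$$\EE_x\bigl(\widehat\alpha(v,u)-\alpha(v,u)\bigr)^2\le\alpha(v,u)^2/32 .$$
The reliable pairs contribute at least $W/2$ to $\EE\|\alpha\|^2$. Choose independent uniform thresholds $\Theta\in[0,1]$, one for each ordered pair of labels. The links of this round are the reliable pairs with $\Theta<\alpha(v,u)^2$. The list consists of the pairs of points with $\Theta<4\widehat\alpha(v,u)^2$. By Markov's inequality, each link is listed with $\PP_x$-probability at least $7/8$, whatever the thresholds. We merge the connected components of the graph of links.

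Let $d$ be the resulting decrease of $N(\nu')$, and let $m'$ be the expected number of links plus the expected length of the list. On average over the thresholds, $m'\le W+4\,\EE\|\widehat\alpha\|^2\le10W$. If the reliable entries in row $v$ have squares summing to $p\le1$, then $v$ starts a link with probability at least $p/2$. Merging lowers the number of points by at least half the number of such $v$, so $d\ge W/8$ on average. We can therefore fix the thresholds so that
$$d\ge m'/160+W/16 .$$
In particular $d\ge4C_0D/n$, so the procedure stops. The same $\Sigma$ serves in all rounds, and we regard links as pairs of representatives. By Lemma~\ref{link}, all the mergings together increase $H$ by at most $C(N-N_1+S+D)$.

\emph{Marking.} Let $\nu'$, $Y'$, $L$ and $W$ now refer to the last system, and put $\beta:=n^{-1/4}$. We mark $v$ as free if $L(v,v)>1-2\beta$ or $|L_v^\circ|>1$, and as bound otherwise. Then
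$$N_F\le(1-2\beta)^{-2}\,\EE\|L\|^2+2W,$$
which gives (b). By~\eqref{subset}, these marks cost at most $CD\log R$. We also mark each point with its class and with the values of the colourings in $Z^0,\dots,Z^{n^2}$, rounded with mean square error at most $\sigma_0^2R^{-4}$. By Lemma~\ref{colours}, this costs at most $Cn^3D\log R$. This defines $\nu_1$, and (a) follows from~\eqref{S}.

\emph{Prediction of the bound points.} Let $\F$ be generated by $Y'$, $\Sigma$ and the set of free points. Take a new look $Z=G+t\xi$ with $t\ge1$. If $v$ is bound and $\widehat L(v,v)\le1-\beta$, we estimate $G_v$ by
$$\frac{\widehat G_v-\widehat L(v,v)Z_v}{1-\widehat L(v,v)} .$$
The error is $(1-\widehat L(v,v))^{-1}$ times
$$(\widehat G-G-tL\xi)_v+t\bigl(L(v,v)-\widehat L(v,v)\bigr)\xi_v+t\langle L_v^\circ,\xi\rangle .$$
The expected sum of $|L_v^\circ|^2$ over bound points is at most $2W$. So by Lemma~\ref{linear}, the total mean square error is at most $Ct^2D/(n\beta^2)=Ct^2\beta^2D$. The other bound points have expected number at most $C_0\beta^2D$, and there we use the estimate $0$.

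Now take $t^{-2}=\beta$. Then $G$ is estimated on the bound points with total mean square error at most $C\beta D$, and~\eqref{immse} gives
$$I(G;Z\mid\F)\le\int_0^\beta\Bigl(N_F+\min\bigl(N,C\beta^2D/s\bigr)\Bigr)ds\le C\beta D .$$

To pass to signs, take $k=\lceil C\log R\rceil$ Gaussian colourings having the same sign $\chi$ and independent absolute values. Look at each at noise $\beta^{-1/2}$. These looks are conditionally independent given $(\omega,\chi,\F)$, so they give information at most $Ck\beta D$ about $\chi$. At a given point, the average of the $k$ colourings has sign $\chi_v$, and has absolute value at least $1/2$ except with probability $R^{-3}$. Hence the sign of the average of the $k$ estimates is wrong on a set of bound points of expected size at most $C\beta D$. By~\eqref{subset},
$$H(\chi_B\mid\F)\le C\beta D\log R .$$
Finally $Y_1$ contains the classes and the rounded colourings, so~\eqref{capacity} gives $I(\chi;\Sigma\mid Y_1)\le(n^2+1)NR^{-4}\le D/R$. This proves (c).
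\end{proof}

We next show that unpredictable colours force a count to have almost full entropy. We write $\chi_O$ for the restriction of $\chi$ to the points with labels in $O$.

\begin{lemma}\label{single}
In any system, let $a$ be a label with $\lambda:=\lambda(a)>0$, and let $O$ be a set of other labels. Put $d:=\lambda\log2-H(\chi_a\mid Y,\chi_O)\ge0$. Then
$$H\bigl(Y(a)\bigm|(Y(b))_{b\in O}\bigr)\ge(\lambda-4d)\,\ell(\lambda)-C\lambda .$$
\end{lemma}

\begin{proof}
The signs split the system into two independent copies of half intensity. Let $Y^\pm$ be their counts at $a$, and $O^\pm$ their counts on $O$. Consider the events $E^\pm:=\{\EE[Y^\pm\mid O^\pm]\ge4\lambda\}$. Write $\EE[Y^+1_{E^+}]=\pi\lambda/2$ and $p:=\PP(E^+)$, so that $\pi\le1$ and $p\le\pi/8$.

The number $d$ is the mean relative entropy of the conditional law of $\chi_a$ with respect to the uniform law. Apply the variational inequality for relative entropy with $\psi:=1_{E^+}-1_{E^-}$. As $\log\cosh\psi\le(1_{E^+}+1_{E^-})/2$,
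$$d\ge\EE\bigl[\psi(Y^+-Y^-)-Y(a)\log\cosh\psi\bigr]\ge\lambda(\pi-p)-\frac\lambda2(\pi+p)\ge\frac{\lambda\pi}4 .$$
Outside $E^+$ we have $\PP(Y^+\ge1\mid O^+)\le4\lambda$. Also, the event $\{Y^+\ge1\}\setminus E^+$ has probability at least $\lambda(1-\pi)/2-\lambda^2/8$. Hence
$$2H(Y^+\mid O^+)\ge\bigl(\lambda(1-\pi)-\lambda^2/4\bigr)\log^+\frac1{4\lambda}\ge(\lambda-4d)\,\ell(\lambda)-C\lambda .$$
The entropy in the statement is at least $H(Y^+,Y^-\mid O^+,O^-)-\lambda\log2$, and the lemma follows.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{key}]
For any system, put
$$\Xi(\nu):=\tau(\nu)-(1+\eps)H(\nu)-\Lambda N(\nu)-2\Lambda\sqrt{N(\nu)D(\nu)} .$$
We claim that from any nonzero $\nu$ the three operations produce a system $\nu'$ with
\begin{equation}\label{gain}
\Xi(\nu')\ge\Xi(\nu)+D(\nu).
\end{equation}
This is enough. Indeed, iterate~\eqref{gain}. The total mass never increases, and tiling by singletons gives $\Xi\le\tau\le|V|\varphi(\|\cdot\|)$. So the successive values of $D$ are summable. Since $D\ge\|\cdot\|\log2$, the mass tends to $0$ or reaches it. Hence $\Xi(\nu)\le0$, and the theorem holds with $C_\eps=3\Lambda$.

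To prove the claim, note that for $N'\le N$ and any $D'\ge0$,
\begin{equation}\label{tangent}
2\Lambda\sqrt{ND}-2\Lambda\sqrt{N'D'}\ge R(D-D').
\end{equation}
Let $\nu_1$ be given by Lemma~\ref{separate}, and let $j:=\lceil R\rceil$. For $0\le i\le j$, obtain $\nu_{1,i}$ from $\nu_1$ by marking the bound points with $i$ independent sign colourings. Each colouring costs at most $\gamma D$, and $n^4\le\gamma R$. So, for $\Lambda$ large,
\begin{equation}\label{cost}
(1+\eps)H(\nu_{1,i})+\Lambda N_1\le(1+\eps)H(\nu)+\Lambda N+6\gamma RD .
\end{equation}
If $D(\nu_{1,j})\le(1-\sqrt\gamma)D$, then $\nu'=\nu_{1,j}$ works: by~\eqref{tangent} and~\eqref{cost}, $\Xi$ increases by at least $(\sqrt\gamma-6\gamma)RD\ge D$. We now assume the contrary.

\emph{Choice of the labels to delete.} List the free labels as $a_1,a_2,\dots$ in increasing order of $\lambda_l:=\lambda(a_l)>0$, and put $\ell_l:=\ell(\lambda_l)$. Let $d_l$ be the number $d$ of Lemma~\ref{single} for the system $\nu_{1,j}$ and the label $a_l$, where $O$ consists of the bound labels and $a_1,\dots,a_{l-1}$. By the chain rule and Lemma~\ref{separate},
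$$\sum_ld_l\le N_F\log2-D(\nu_{1,j})+\gamma D\le3\sqrt\gamma\,D .$$
Put $\eta:=\eps/3$ and $c_l:=4d_l-\eta\lambda_l$. Let $l_0$ be the least index with $\sum_{l\ge l_0}c_l\ell_l\le0$, an empty sum being allowed. Then $\sum_{l'\le l<l_0}c_l\ell_l>0$ for every $l'<l_0$. As $1/\ell_l$ is nondecreasing, summation by parts gives $\sum_{l<l_0}c_l\ge0$. Therefore
\begin{equation}\label{kept}
\sum_{l<l_0}\lambda_l\le12\sqrt\gamma\,D/\eta .
\end{equation}
Let $\nu'_i$ be obtained from $\nu_{1,i}$ by deleting the labels $a_l$ with $l\ge l_0$, and let $Y'_i$ be its set of points. With $K:=\sum_{l\ge l_0}\lambda_l\ell_l$, we have
\begin{equation}\label{tau}
\tau(\nu'_i)\ge\tau(\nu)-K-N_F .
\end{equation}

\emph{Choice of $i$.} The number $\Gamma_i:=H(\nu_{1,i})-H(\nu'_i)$ is the conditional entropy of the deleted counts given $Y'_i$. It is nonincreasing in $i$. Using Lemma~\ref{single} and the definition of $l_0$ for the last inequality, we get
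\begin{equation}\label{Gamma}
K+N_F\ge\Gamma_0\ge\dots\ge\Gamma_j\ge(1-\eta)K-CN_F .
\end{equation}
So there is $i<j$ with $\Gamma_i-\Gamma_{i+1}\le(\eta K+CN_F)/R$. This difference is the mutual information between the deleted counts and $\chi_B$, given $Y'_i$. Hence, by Lemma~\ref{separate}(c) and~\eqref{kept},
$$D(\nu'_i)\le\gamma D+(\eta K+CN_F)/R+12\sqrt\gamma\,D/\eta .$$
Combining this with~\eqref{tangent}, \eqref{cost}, \eqref{tau}, \eqref{Gamma} and $N_F\le2D$, we obtain
$$\Xi(\nu'_i)-\Xi(\nu)\ge\bigl((1+\eps)(1-\eta)-1-\eta\bigr)K+\bigl(1-7\gamma-12\sqrt\gamma/\eta\bigr)RD-CD .$$
The coefficient of $K$ is nonnegative. The remaining terms add up to at least $D$ once $\Lambda$ is large in terms of $\eps$. This proves~\eqref{gain}.
\end{proof}

\section{Computation of the Poisson entropy}\label{Sec:lower}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{upper} and~\ref{dual}, every $T$-point process, and in particular the Poisson one, has entropy at most $\htil(T)\le\hsp(T)$. It remains to show that $\hsp(T)\le h(T_*)$.

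Let $P$ be $\kappa$-spread, with core $A$, and fix integers $b,m\ge1$. Let $V$ be the set of pairs $(i,a)$ with $0\le i<bm$. The \emph{name} of $x\in X$ is $\{(i,a)\in V:T^ix\in P_a\}$. Cut the time interval into $m$ blocks of length $b$. We regard each nonempty name as a particle, whose labels are its nonempty intersections with the blocks. Let $\nu$ be the resulting image of $\mu$.

In any tiling of $\nu$, a tile $w$ satisfies $q(w)\le\prod_{(i,a)\in w}\kappa_a$, because $P$ is spread. Hence
$$\tau(\nu)\ge bm\sum_a\mu(P_a)\log\frac1{\kappa_a}.$$
The counts of labels in the successive blocks are $m$ consecutive terms of a stationary process of finite entropy, which is a factor of $T_*^b$. So $\lim_mH(\nu)/m\le b\,h(T_*)$. Finally, if $r_A$ denotes the return time to $A$,
$$\frac{N(\nu)}m=\mu\Bigl(\bigcup_{0\le i<b}T^{-i}A\Bigr)=\sum_{0\le i<b}\mu\bigl(A\cap\{r_A>i\}\bigr),$$
and this is $o(b)$ by conservativity. Apply Theorem~\ref{key}, divide by $bm$, and let $m\to\infty$, then $b\to\infty$, then $\eps\to0$. We get $\sum_a\mu(P_a)\log(1/\kappa_a)\le h(T_*)$.
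\end{proof}

\begin{proof}[Proof of Corollary~\ref{GW}]
The first two conditions are equivalent by Theorem~\ref{main}, and the third implies the first. Assume $\htil(T)=0$, and let $\rho$ be a quasi-factor. Given $\rho$, take a Poisson process on $X\times[0,\infty)$ whose intensity is the product of $\rho$ and Lebesgue measure. The pair is stationary under $T$. Let $\Pi_t$ be the projection on $X$ of the points in $X\times[0,t]$. By Proposition~\ref{upper}, $\Pi_t$ has zero entropy for every $t\ge1$. For each $B$ of finite measure, $\Pi_t(B)/t\to\rho(B)$ almost surely. So $\rho$ is measurable with respect to the Pinsker $\sigma$-algebra of the pair.
\end{proof}

\section{Comments and open questions}

Theorem~\ref{main} makes the example of~\cite{JR} quantitative. There $T$ is built over the dyadic odometer on a set $A$ of measure $1$. In the $n$th tower of the odometer, the return time to $A$ on the middle rung is uniform on $k_n$ values. It is independent of the return times on the other rungs of the same fibre, the roof excepted. Positive Poisson entropy is obtained in~\cite{JR} for sufficiently large, unspecified $k_n$. We claim that
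$$h(T_*)\ge\liminf_n2^{-n}\log k_n .$$

Let $c>0$ be smaller than this lower limit, and let $B$ be the base of the $m$th tower. Suppose that an orbit visits $B$ at $r\ge2$ prescribed times. Let $n$ be least such that the first and last of these visits lie in one fibre of the $n$th tower. Then $2^n\ge r2^m$, and the middle rung is crossed between the two visits. For each of the fewer than $4^n$ possible pairs of rungs, the elapsed time takes its prescribed value on a set of measure at most $2^{-n}/k_n$. So, for $m$ large, the set of such points has measure at most
$$\sum_{2^n\ge r2^m}2^n/k_n\le\exp(-cr2^m).$$
Cut $B$ into finitely many pieces of measure at most $\kappa:=\exp(-c2^m)$. This partition is spread with constant weight $\kappa$, and $\mu(B)\log(1/\kappa)=c$, which proves the claim. For instance, $k_n=2^{2^n}$ already gives Poisson entropy at least $\log2$.

\bigskip

Some questions remain. Does Theorem~\ref{key} hold with $\eps=0$ and an absolute constant? That theorem involves no group, so we expect Theorem~\ref{main} to extend to conservative free actions of amenable groups. For a non-amenable group, $\htil$ still makes sense: how is it related to the Rokhlin entropy of the Poisson suspension? Finally, our formulas give the entropy of the whole suspension. Is there a similar formula for the entropy of a single infinitely divisible process, such as the number of particles in a given set?

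\end{document}
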